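# The restriction conjecture implies sharp small cap decoupling for the paraboloid

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oh showed that the restriction conjecture implies $\ell^p$ decoupling into canonical caps, of size $R^{-1/2}$. We show that, for the elliptic paraboloid in any dimension, it implies sharp decoupling into caps of size $R^{-\alpha}$ for every $\frac12\le\alpha\le1$. Combined with the restriction estimate that follows from OpenAI's recent preprint on local smoothing, this settles the small cap decoupling conjecture for cubical caps in all dimensions.

## 1. Introduction

Fix $d\ge1$. Write $e(s)=e^{2\pi is}$ and $Eg(x,t)=\int g(y)e(x\cdot y+t|y|^2)\,dy$. The restriction conjecture for the paraboloid in $\mathbb R^{d+1}$ states that, for $g$ supported in $[0,1]^d$,
$$\|Eg\|_{L^p(\mathbb R^{d+1})}\le C_p\|g\|_p\qquad\text{for all }p>2+\tfrac2d. \tag{Res$_d$}$$

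The *cap* over a box $B\subset\mathbb R^d$ is $\gamma=\{(\xi,\tau):\xi\in B,\ |\tau-|\xi|^2|\le R^{-1}\}$. Throughout, $F_\gamma\in L^2(\mathbb R^{d+1})$ has Fourier support in $\gamma$.

For $\vec\alpha\in[\frac12,1]^d$, put $|\vec\alpha|=\sum\alpha_i$ and cover $[-1,1]^d$ by a grid of $R^{-\alpha_1}\times\dots\times R^{-\alpha_d}$ boxes. The small cap decoupling conjecture [DGW, GMO] asserts that
$$\Big\|\sum_\gamma F_\gamma\Big\|_p\le C_\varepsilon R^{|\vec\alpha|(\frac12-\frac1p)+\varepsilon}\Big(\sum_\gamma\|F_\gamma\|_p^p\Big)^{1/p} \tag{1.1}$$
for $2\le p\le2+2/|\vec\alpha|$. This range cannot be enlarged.

### Previous results

- Bourgain and Demeter [BD] proved the case $\vec\alpha=(\frac12,\dots,\frac12)$.
- Demeter, Guth and Wang [DGW] proved the case $d=1$.
- Guth, Maldague and Oh [GMO] proved the case $|\vec\alpha|\le\frac{d+1}2$. They also recorded that the case $\vec\alpha=(1,\dots,1)$ is equivalent to (Res$_d$).
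- Oh [Oh] showed that (Res$_d$) implies the Bourgain–Demeter case in $\mathbb R^{2d+1}$. He proved the same for hyperbolic paraboloids.
- OpenAI's preprint [OAI] on the local smoothing conjecture yields (Res$_d$) for every $d$; see [W, §1.1]. The reverse square function estimate for elliptic quadrics was then deduced from [OAI] in [SF].

The estimates in the last item are critical at $p=2+\frac2d$. This is below the critical exponent of (1.1) unless all $\alpha_i=1$. For cubical caps, $\alpha_1=\dots=\alpha_d=\alpha$, the range $\frac12+\frac1{2d}<\alpha<1$ has, to my knowledge, remained open for every $d\ge2$.

### New results

Let $\theta$ range over the grid cubes of side $R^{-1/2}$. Write $\gamma\prec\theta$ if the box under $\gamma$ has its centre in $\theta$.

**Theorem 1.** *Assume* (Res$_d$). *Let $\frac12\le\alpha\le1$ and $2\le p\le2+\frac2{d\alpha}$. Let $\gamma$ range over the caps above a family of disjoint axis-parallel boxes in $[-2,2]^d$, all of whose side lengths lie in $[R^{-\alpha},R^{-1/2}]$. Then for every $\varepsilon>0$,*
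$$\Big\|\sum_\gamma F_\gamma\Big\|_p\le C_{d,\alpha,p,\varepsilon}\,R^{\frac d2(\frac12-\frac1p)+\varepsilon}\Big(\sum_\theta\Big\|\Big(\sum_{\gamma\prec\theta}|F_\gamma|^2\Big)^{1/2}\Big\|_p^p\Big)^{1/p}.$$

**Corollary 2.** *Assume* (Res$_d$).

(a) *Inequality (1.1) holds for $2\le p\le2+\frac{2}{d\max_i\alpha_i}$. In particular, for cubical caps it holds in the full conjectured range, for every $\alpha\in[\frac12,1]$.*

(b) *Let $0\le\sigma\le1$, $p\ge2$ and $|a_k|\le1$. For every interval $I$ of length $N^{-\sigma}$,*
$$\int_I\int_{[0,1]^d}\Big|\sum_{k\in\{1,\dots,N\}^d}a_ke(k\cdot x+|k|^2t)\Big|^pdx\,dt\le C_\varepsilon N^\varepsilon\big(N^{\frac{dp}2-\sigma}+N^{dp-d-2}\big).$$

**Scope.** The proof of the implication uses one deep published result, the refined decoupling theorem [GIOW]. The preprint [OAI], which I have not independently verified, is needed only to remove the hypothesis (Res$_d$). I do not obtain the full conjectured range for unequal $\alpha_i$, and I do not treat hyperbolic paraboloids.

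### The idea

We follow a solution of the Schrödinger equation through shorter and shorter time scales, and record its maximal density on phase space tubes of length $L$. At each step there are two options:

- *Lengthen* the tubes. The density then increases by at most a constant factor.
- *Shorten* the tubes. The restriction estimate then controls the moment of order $1/d$ of the new density.

To pass from caps of size $R^{-\alpha}$ to pointwise values, we must shorten in a proportion $\alpha=k/n$ of the steps. We track $n$ densities of the same function on staggered schedules, so that exactly $k$ are shortened at each step. Hölder's inequality then controls a moment of total order $n/(dk)=1/(d\alpha)$, which is the critical one.

The staggering is inspired by Oh's alternation between two groups of variables.

## 2. Preliminaries

Put $q=1+\frac1d$, $D=-i\nabla$ and $U(t)=e^{-it|D|^2/2}$. Fix an even smooth $0\le\chi\le1$ that equals $1$ on $B(0,1)$ and is supported in $B(0,2)$. Let $P_L=\chi(D/L)$.

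We write $X\lessapprox Y$ if $X\le C_\varepsilon\Lambda^\varepsilon Y$ for all $\varepsilon>0$, where $\Lambda\ge2$ is the large parameter in use ($L$, $\lambda$ or $R$).

**Lemma 3.** *Let $\mathcal H$ be a Hilbert space and $p_*>2$. Let $\mathcal T=\mathcal T_\Lambda$ be linear maps from $\ell^2(\mathcal H)$ to functions on a measure space, with $\|\mathcal Th\|_2\lesssim\|h\|_{\ell^2}$ and $\|\mathcal Th\|_\infty\lesssim\Lambda^C\|h\|_{\ell^\infty}$. Suppose that*
$$\|\mathcal Th\|_s^s\lessapprox\|h\|_{\ell^\infty}^{s-2}\|h\|_{\ell^2}^2$$
*for a set of exponents $s$ with supremum $p_*$. Then $\|\mathcal Th\|_p\lessapprox\|h\|_{\ell^p}$ for $2\le p\le p_*$.*

*Proof.* Let $\tilde p>p_*$. By the $L^\infty$ bound, the hypothesis holds at $\tilde p$ with an extra factor $\Lambda^{C(\tilde p-s)}$. Splitting $h$ by the dyadic size of its entries gives a bound $\ell^{\tilde p,1}(\mathcal H)\to L^{\tilde p}$. Apply real interpolation with the $L^2$ bound, and take $s$ and $\tilde p$ close to $p_*$. ∎

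The next lemma is known; see Rogers [R]. It is our only use of (Res$_d$), which we assume from now on.

**Lemma 4.** *For $2\le p\le2q$, $\ \|U(t)P_Lf\|_{L^p(\mathbb R^d\times[-1,1])}\lessapprox\|f\|_p$.*

*Proof.* Let $2q<p\le2+\frac4d$, and let $f$ be supported in $[0,L]^d$. We have
$$|U(t)f(x)|=(2\pi|t|)^{-d/2}\,\big|Ef\big(-\tfrac x{2\pi t},\tfrac1{4\pi t}\big)\big|.$$
Changing variables in the $L^p$ integral produces the weight $|t|^{d+2-dp/2}\le1$. Rescaling (Res$_d$) therefore gives
$$\|U(t)P_Lf\|_{L^p(\mathbb R^d\times[-1,1])}\lesssim L^{d-(2d+2)/p}\|f\|_p .$$

For $|t|\le1$, the kernel $k_t$ of $U(t)P_L$ satisfies
$$|k_t|\lesssim L^d,\qquad |k_t(x)|\lesssim|x|^{-d-1}\quad\text{for }|x|\ge4L, \tag{2.1}$$
by integration by parts. The part of $k_t$ in $|x|\ge4L$ defines an operator of norm $O(1)$. For the other part, the outputs from different $L$-cubes have bounded overlap. So the support assumption can be dropped.

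Now interpolate with the $L^2$ bound and let $p\downarrow2q$. ∎

## 3. Replacing $L^p$ data by local $L^2$ averages

Let $\phi(x)=\pi^{-d/4}e^{-|x|^2/2}$ and
$$Sf(x)=(|f|^2*\phi^2)^{1/2}(x)=\|\phi(D-\eta)f(x)\|_{L^2(d\eta)}.$$
Let $\|f\|_{p,2}$ be the $\ell^p$ norm of the numbers $\|f\|_{L^2(\square)}$, where $\square$ ranges over the unit lattice cubes. For $p\ge2$ we have $\|f\|_{p,2}\sim\|Sf\|_p$.

By the Marcinkiewicz–Zygmund theorem, Lemma 4 also holds for Hilbert-valued functions. In particular,
$$\|S(U(t)P_Lf)\|_{L^{2q}(\mathbb R^d\times[0,1])}\lessapprox\|Sf\|_{2q}. \tag{3.1}$$

**Proposition 5.** *For every fixed Schwartz function $\zeta$,*
$$\|U(t)\zeta(D/L)f\|_{L^{2q}(\mathbb R^d\times[0,9])}\lessapprox\|Sf\|_{2q}.$$

This is a form of the reverse square function estimate, which [SF] derives using energy identities internal to [OAI]. We derive it from (Res$_d$) and refined decoupling.

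### Refined decoupling

Choose $\psi$ with $\hat\psi\in C_c^\infty([-1,1]^d)$ and $\sum_{\eta\in\mathbb Z^d}|\hat\psi(\cdot-\eta)|^2$ constant. After normalization, the functions
$$\psi_w(x)=e^{i\eta\cdot x}\psi(x-y),\qquad w=(y,\eta)\in\mathbb Z^{2d},$$
form a Parseval frame. They satisfy $|U(t)\psi_w(x)|=|U(t)\psi|(x-y-t\eta)$.

Let $\mathbb W$ be a finite set of indices with $|\eta|\lesssim L$, and put
$$\nu_\ell(x,t)=\#\{w\in\mathbb W:|x-y-t\eta|\le\ell\}.$$
Suppose that $a/2<|c_w|\le a$ on $\mathbb W$, that $M\ge1$, and that $\nu_{L^\delta}\le M$ on a set $Y\subset\mathbb R^d\times[0,1]$. The refined decoupling theorem states that, for $\varepsilon,\delta>0$,
$$\int_Y\Big|\sum_{w\in\mathbb W}c_wU(t)\psi_w\Big|^{2+\frac4d}\le C_{\varepsilon,\delta}L^\varepsilon M^{\frac2d}a^{2+\frac4d}\,\#\mathbb W. \tag{3.2}$$
This is [GIOW, Theorem 4.2], in the global form of [GMO, Lemma 3.2], after inserting a band-limited time cutoff and rescaling by $(x,t)\mapsto(Lx,L^2t)$.

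As in [WW], we combine (3.2) with an $L^2$ estimate by splitting according to multiplicity.

**Lemma 6.** *Let $\|f\|_{\infty,2}\le1$, $m=\|f\|_2^2$ and $u=U(t)P_Lf$ on $\mathbb R^d\times[0,1]$. Then, uniformly in $H\ge1$,*
$$\int_{\{|u|>H\}}|u|^2\lessapprox H^{-1/d}m .$$

*Proof.* Write $P_Lf=\sum c_w\psi_w$ with $c_w=\langle P_Lf,\psi_w\rangle$. Only $|\eta|\lesssim L$ occur, and $\sum|c_w|^2\le m$. Since $\|P_Lf\|_{\infty,2}\lesssim1$, Bessel's inequality on unit cubes and the decay of $\psi$ give
$$\sup_y\sum_\eta|c_{y,\eta}|^2\lesssim1. \tag{3.3}$$

The terms with $|c_w|\le L^{-d}$ contribute at most a constant $C_0$ to $|u|$. We may assume $H\ge2C_0$, since otherwise the claim follows from $L^2$ conservation. Split the other terms into $J\lesssim\log L$ classes $a/2<|c_w|\le a$, with sums $u_a=U(t)f_a$. Then
$$|u|^2\mathbf 1_{|u|>H}\le4J^2\sum_a|u_a|^2\mathbf 1_{|u_a|>H/2J}.$$

Fix one class $\mathbb W$. By (3.3), both $(Sf_a)^2$ and $a^2\sum_{\mathbb W}|\psi_w|^2$ are $O(1)$. Both also have integral $O(m)$. So (3.1) and the Hilbert-valued Lemma 4, with $CL$ in place of $L$, give
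$$\|Su_a\|_{2q}^{2q}\lessapprox m,\qquad\Big\|a^2\sum_{\mathbb W}|U(t)\psi_w|^2\Big\|_q^q\lessapprox m .$$
For $\ell\ge1$ and $t\in[0,1]$ we have $\mathbf 1_{B(0,2\ell)}\lesssim|U(t)\psi|^2*\mathbf 1_{B(0,C\ell)}$. Hence
$$\|a^2\nu_{2\ell}\|_q^q\lessapprox\ell^{dq}m .$$

Take $\ell=L^\delta$, $Y=\{a^2\nu_\ell\le H\}$ and $Z=\{a^2\nu_{2\ell}>H\}$. Since $a\lesssim1$ and $a^2\#\mathbb W\le4m$, inequality (3.2) gives $\int_Y|u_a|^{2+4/d}\lessapprox H^{2/d}m$. Therefore
$$\int_{Y\cap\{|u_a|>H/2J\}}|u_a|^2\lessapprox H^{-2/d}m .$$

The set $Z$ contains the spatial $1$-neighbourhood of $Y^c$, and $|Z|\lessapprox\ell^{dq}H^{-q}m$. Thus
$$\int_{Y^c}|u_a|^2\lesssim\int_Z(Su_a)^2\le|Z|^{1-1/q}\|Su_a\|_{2q}^2\lessapprox L^\delta H^{-1/d}m .$$
Since $\delta>0$ is arbitrary, the lemma follows. ∎

*Proof of Proposition 5.* Fix $2<s<2q$. Let $\Gamma(L)$ be the best constant in
$$\int_0^1\|U(t)P_Lf\|_s^s\,dt\le\Gamma(L)\|f\|_{\infty,2}^{s-2}\|f\|_2^2 .$$
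By complex conjugation, the same constant works on $[-1,0]$. By (2.1), $\|U(t)P_Lf\|_\infty\lesssim L^{2d}\|f\|_{\infty,2}$. Hence
$$\beta:=\limsup_{L\to\infty}\frac{\log\Gamma(L)}{\log L}<\infty .$$
We show that $\beta\le0$.

Let $f,m,u$ be as in Lemma 6, and take $H=L^\kappa$ with $\kappa>0$. By Lemma 6, (3.1) and Chebyshev's inequality, there is $t_0\in[0,1]$ such that $b=u(t_0)\mathbf 1_{|u(t_0)|>H}$ satisfies
$$\|b\|_2^2\lessapprox H^{-1/d}m,\qquad\|b\|_{2q,2}^{2q}\lessapprox m. \tag{3.4}$$
Restart the evolution at this time:
$$u(t)=U(t-t_0)P_{2L}\big(u(t_0)-b\big)+U(t-t_0)P_{2L}b .$$
We have $\|u(t_0)-b\|_s^s\le H^{s-2}m$, so Lemma 4 controls the first term.

For the second term, split $b$ into $O(\log L)$ pieces $b_j$. The piece $b_0$ lives on the cubes with $\|b\|_{L^2(\square)}\le1$. For $j\ge1$, $b_j$ lives on the cubes with $2^{j-1}<\|b\|_{L^2(\square)}\le2^j$.

By (3.4), $2^{j(2q-2)}\|b_j\|_2^2\lessapprox m$ for all $j\ge0$. Put $\vartheta=\frac{s-2}{2q-2}<1$ and $c=(1-\vartheta)/d>0$. Then
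$$2^{j(s-2)}\|b_j\|_2^2=\big(2^{j(2q-2)}\|b_j\|_2^2\big)^{\vartheta}\big(\|b_j\|_2^2\big)^{1-\vartheta}\lessapprox H^{-c}m .$$
Applying the definition of $\Gamma(2L)$ to each $b_j$, we obtain
$$\Gamma(L)\lessapprox L^{\kappa(s-2)}+L^{-c\kappa}\,\Gamma(2L).$$
Thus $\beta\le\max\{\kappa(s-2),\beta-c\kappa\}$, which forces $\beta\le\kappa(s-2)$. Letting $\kappa\to0$ gives $\Gamma(L)\lessapprox1$.

Lemma 3, with $\mathcal H=L^2([0,1]^d)$, now proves the proposition for $\zeta=\chi$ on the time interval $[0,1]$. Parabolic rescaling by a factor $3$ gives the interval $[0,9]$.

For general $\zeta$, write $\zeta(D/L)=\sum_{j\ge0}\zeta_j(D/L)P_{2^{j+1}L}$, where the $\zeta_j$ are the smooth dyadic pieces of $\zeta$. The kernel of $\zeta_j(D/L)$ has $L^1$ norm $O(2^{-j})$, so the estimates can be summed. ∎

## 4. Densities in phase space

We use standard facts about the Wigner transform
$$Wf(x,\xi)=(2\pi)^{-d}\int f(x+\tfrac y2)\overline{f(x-\tfrac y2)}\,e^{-iy\cdot\xi}dy ;$$
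see [F].

A $2\times2$ matrix acts on $z=(x,\xi)\in\mathbb R^{2d}$ by acting on each pair $(x_i,\xi_i)$. For a positive semidefinite $2\times2$ matrix $\Sigma$, let $G_\Sigma$ be the centred Gaussian probability measure with covariance $\frac12\Sigma\otimes I_d$. Then $G_\Sigma*G_{\Sigma'}=G_{\Sigma+\Sigma'}$, and $G_{aI}$ has density $(\pi a)^{-d}e^{-|z|^2/a}$. Define
$$\rho_\Sigma f=Wf*G_\Sigma,\qquad Qf=\rho_If,\qquad[a,b]=\operatorname{diag}(a^2,b^2).$$

With $\phi_z(y)=e^{iy\cdot\xi}\phi(y-x)$, the map $Vf(z)=(2\pi)^{-d/2}\langle f,\phi_z\rangle$ is an isometry into $L^2(\mathbb R^{2d})$, and $Qf=|Vf|^2$. By scaling,
$$\rho_{[1/L,L]}f(x,\eta)=L^{-d}\,\big|\phi\big(\tfrac{D-\eta}L\big)f(x)\big|^2. \tag{4.1}$$

For each $M\in SL_2(\mathbb R)$ there is a unitary operator $\mathcal U_M$ with $W(\mathcal U_Mf)=Wf\circ M^{-1}$. Consequently,
$$\rho_{M\Sigma M^T}(\mathcal U_Mf)=(\rho_\Sigma f)\circ M^{-1}. \tag{4.2}$$
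The operator $U(t)$ corresponds to $\Phi_t=\begin{pmatrix}1&t\\0&1\end{pmatrix}$. The dilation $\mathrm{Dil}_Kf=K^{-d/2}f(\cdot/K)$ corresponds to $\operatorname{diag}(K,K^{-1})$.

If $\det\Sigma\ge1$, then $\Sigma=aMM^T$ with $a\ge1$ and $M\in SL_2(\mathbb R)$. In that case $\rho_\Sigma f\ge0$ and $\int\rho_\Sigma f=\|f\|_2^2$.

For a Borel set $\Omega\subset\mathbb R^{2d}$, let $T_\Omega=V^*\mathbf 1_\Omega V$. Over a partition of $\mathbb R^{2d}$, these operators sum to the identity. The kernel of $VV^*$ has modulus $(2\pi)^{-d}e^{-|z-z'|^2/4}=2^dG_{4I}(z-z')$. Since $V^*$ is a contraction, and by Jensen's inequality,
$$\|T_\Omega f\|_2^2\le\int_\Omega Qf,\qquad Q(T_\Omega f)\le4^d(\mathbf 1_\Omega Qf)*G_{4I}. \tag{4.3}$$

**Lemma 7.** *If $\det\Sigma\ge1$, $\det\Sigma'\ge1$ and $\Sigma\le C\Sigma'$ with $C\ge1$, then $\|\rho_{\Sigma'}f\|_r\le(20C)^d\|\rho_\Sigma f\|_r$ for $1\le r\le\infty$.*

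*Proof.* By (4.2) we may take $\Sigma'=aI$ with $a\ge1$. Use (4.3) with $\Omega=\mathbb R^{2d}$, together with $a+3\le5Ca-1\le5C(a+3)$. This gives
$$\rho_{aI}f\le4^d\,Qf*G_{(a+3)I}\le(20C)^d\,Qf*G_{(5Ca-1)I}=(20C)^d\,\rho_\Sigma f*G_{5C\Sigma'-\Sigma}.$$
Now take $L^r$ norms. ∎

For $L\ge1$, define the *density at length $L$* by
$$A_L(f)=\inf\big\{\|\rho_{I+vv^T}f\|_\infty:\ v\in[0,\infty)^2,\ |v|=L\big\}.$$
Since $\rho_{I+vv^T}f=Qf*G_{vv^T}$, this is nonincreasing in $L$. Lemma 7 and (4.3) give
$$\|Qf\|_\infty\lesssim L^{2d}A_L(f),\qquad A_L(T_\Omega f)\le4^dA_L(f). \tag{4.4}$$

Fix $K\ge3$. One step of our iteration replaces $f$ by
$$f_t=\mathrm{Dil}_KU(t)f,\qquad t\in[1,2].$$
The constants in the next two lemmas do not depend on $K$.

**Lemma 8 (lengthening).** *For $L\ge1$ and every $t\in[1,2]$, $\ A_{KL}(f_t)\lesssim A_L(f)$.*

*Proof.* Let $M=\operatorname{diag}(K,K^{-1})\Phi_t$, and let $v\in[0,\infty)^2$ have length $L$. The vector
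$$v'=Mv=(K(v_1+tv_2),\,v_2/K)$$
lies in $[0,\infty)^2$, and $KL\le|v'|\le3KL$. Put $c=(v_1+tv_2)^{-1}\le1$. Then
$$Me_1=cv'-(0,cv_2/K),\qquad Me_2=tMe_1+(0,1/K).$$
So each column of $M$ is a bounded multiple of $v'$ plus a bounded vector. With $v''=KLv'/|v'|$, it follows that
$$M(I+vv^T)M^T\le C(I+v''v''^T).$$
Apply (4.2) and Lemma 7, and take the infimum over $v$. ∎

**Lemma 9 (shortening).** *Let $L\ge K$ and $w=(0,L/K)$. Then*
$$\int_1^2\|\rho_{I+ww^T}f_t\|_q^q\,dt\lessapprox A_L(f)^{1/d}\|f\|_2^2 .$$

*Proof.* We first claim that, for every $g\in L^2$,
$$\int_0^9\|\rho_{[1/L,L]}U(t)g\|_q^q\,dt\lessapprox\|\rho_{[1,L]}g\|_q^q. \tag{4.5}$$
Put $L_1=\sqrt2L$, so that $\phi(\xi/L)=\pi^{d/4}\phi(\xi/L_1)^2$. By Proposition 5 and Galilean invariance, uniformly in $\eta$,
$$\int_0^9\big\|\phi\big(\tfrac{D-\eta}L\big)U(t)g\big\|_{2q}^{2q}dt\lessapprox\Big\|\big|\phi\big(\tfrac{D-\eta}{L_1}\big)g\big|^2*\phi^2\Big\|_q^q .$$
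Multiply by $L^{-dq}$, integrate in $\eta$, and use (4.1). The right side becomes a constant times $\|\rho_\Sigma g\|_q^q$, where $\Sigma=\operatorname{diag}(1+L_1^{-2},L_1^2)\ge[1,L]$. This proves (4.5).

Now let $v=L\omega$, where $\omega\in[0,\infty)^2$ is a unit vector. Set
$$c=\omega_1+3\omega_2\in[1,\sqrt{10}],\qquad M_0=\begin{pmatrix}\omega_2&-\omega_1\\1/c&3/c\end{pmatrix},\qquad g=\mathcal U_{M_0}f .$$
The matrix $M_0$ is bounded, has determinant $1$, and sends $\omega$ to $e_2$. So $M_0(I+vv^T)M_0^T\le C[1,L]$. By (4.2) and Lemma 7,
$$\|\rho_{[1,L]}g\|_q^q\le\|\rho_{[1,L]}g\|_\infty^{1/d}\|g\|_2^2\lesssim\|\rho_{I+vv^T}f\|_\infty^{1/d}\|f\|_2^2. \tag{4.6}$$

For $t\in[1,2]$ put
$$t'=\frac{c(\omega_1+t\omega_2)}{3-t}\in[0,9],\qquad\text{so that}\qquad\frac{dt'}{dt}=\frac{c^2}{(3-t)^2}\sim1 .$$
The matrix $M_1=\Phi_{t'}M_0\Phi_{-t}\in SL_2(\mathbb R)$ is bounded, and the choice of $t'$ makes it lower triangular. Hence $\operatorname{diag}(L,L^{-1})M_1\operatorname{diag}(L^{-1},L)$ is bounded with determinant $1$. This means that $M_1[1/L,L]M_1^T$ and $[1/L,L]$ are comparable as quadratic forms.

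Since $W(U(t')g)=W(U(t)f)\circ M_1^{-1}$, Lemma 7 yields
$$\|\rho_{[1/L,L]}U(t)f\|_q\lesssim\|\rho_{[1/L,L]}U(t')g\|_q. \tag{4.7}$$

Finally, (4.2) gives $\|\rho_{I+ww^T}f_t\|_q=\|\rho_{\Sigma'}U(t)f\|_q$ with $\Sigma'=\operatorname{diag}(K^{-2},K^2+L^2)$. Since $L\ge K$, we have $\Sigma'\ge[1/L,L]$, so this norm is at most the left side of (4.7). Combine (4.5)–(4.7) and take the infimum over $v$. ∎

## 5. The staggered iteration

**Proposition 10.** *Let $\alpha=k/n\in[\frac12,1]$ be rational, and let $r=1+\frac1{d\alpha}$. As $\lambda\to\infty$, uniformly in $f\in L^2(\mathbb R^d)$,*
$$\int_{3/2}^2\|\rho_{[1/\lambda,\lambda]}U(t)f\|_r^r\,dt\lessapprox A_{\lambda^{2\alpha-1}}(f)^{r-1}\|f\|_2^2 .$$

For $\mathbf L=(L_1,\dots,L_n)$, define
$$\mathcal E_{\mathbf L}(f)=\|f\|_2^2\prod_{j=1}^nA_{L_j}(f)^{1/(dk)} .$$
The exponents of the densities add up to $n/(dk)=r-1$.

**Lemma 11 (one step).** *Suppose $K\le L_j\le\lambda^3$ for all $j$. Let $\mathcal C\subset\{1,\dots,n\}$ have $k$ elements. Put $L_j'=L_j/K$ for $j\in\mathcal C$, and $L_j'=KL_j$ otherwise.*

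*Then, for each $f\in L^2$, there is a function $\Psi$ with $\int_1^2\Psi\lessapprox\mathcal E_{\mathbf L}(f)$ and the following property. Each $f_t$ is a sum of $O((\log\lambda)^k)$ functions $g$ with $\mathcal E_{\mathbf L'}(g)\le\Psi(t)$.*

*Proof.* Assume $f\ne0$. Write $a_j=A_{L_j}(f)>0$ and $\mu=Qf_t$.

For $j\in\mathcal C$, let $w_j=(0,L_j')$. Let $\mathbb E_j$ average in the variable $\xi$ over the lattice cubes of side $L_j'$. For nonnegative $h$,
$$\mathbb E_jh\lesssim h*G_{w_jw_j^T},\qquad\sup\,(h*G_{w_jw_j^T})\lesssim\sup\mathbb E_jh. \tag{5.1}$$
By (4.4) and Lemma 8, $\mathbb E_j\mu\le\|\mu\|_\infty\lesssim\lambda^Ca_j$. So $\mathbb R^{2d}$ is partitioned by $O(\log\lambda)$ of the sets
$$\Omega_{j,0}=\{\mathbb E_j\mu\le a_j\},\qquad\Omega_{j,i}=\{2^{i-1}a_j<\mathbb E_j\mu\le2^ia_j\}\quad(i\ge1).$$
Decompose $f_t$ into the pieces $g=T_\Omega f_t$, where $\Omega=\bigcap_{j\in\mathcal C}\Omega_{j,i_j}$.

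For $j\notin\mathcal C$, (4.4) and Lemma 8 give $A_{L_j'}(g)\lesssim a_j$.

For $j\in\mathcal C$, multiplication by $\mathbf 1_{\Omega_{j,i_j}}$ commutes with $\mathbb E_j$. So (4.3) and (5.1) give
$$A_{L_j'}(g)\lesssim\sup\mathbb E_j(\mathbf 1_{\Omega_{j,i_j}}\mu)\le2^{i_j}a_j,\qquad\|g\|_2^2\le\int_{\Omega_{j,i_j}}\mathbb E_j\mu .$$
Treating $i_j=0$ and $i_j\ge1$ separately, we get
$$\|g\|_2^2\,A_{L_j'}(g)^{1/d}\lesssim\Psi_j(t):=a_j^{1/d}\|f\|_2^2+\|\mathbb E_j\mu\|_q^q .$$
By (5.1) and Lemma 9, $\int_1^2\Psi_j\lessapprox a_j^{1/d}\|f\|_2^2$.

Since $\#\mathcal C=k$, we may take the geometric mean over $j\in\mathcal C$. This gives
$$\mathcal E_{\mathbf L'}(g)\le\Psi(t):=C\prod_{j\in\mathcal C}\Psi_j(t)^{1/k}\prod_{j\notin\mathcal C}a_j^{1/(dk)} .$$
Hölder's inequality shows that $\int_1^2\Psi\lessapprox\mathcal E_{\mathbf L}(f)$. ∎

*Proof of Proposition 10.* Fix an integer $b\ge1$. Put $N=nb$ and $K=\lambda^{1/N}$, with $\lambda$ so large that $K\ge3$.

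**The schedule.** Let every entry of $\mathbf L^{(0)}$ equal
$$K^n\lambda^{2\alpha-1}=K^{n+(2k-n)b}.$$
For $1\le i\le N$, obtain $\mathbf L^{(i)}$ from $\mathbf L^{(i-1)}$ as in Lemma 11, with $\mathcal C=\{i,i+1,\dots,i+k-1\}$ modulo $n$.

In each block of $n$ steps, every entry is shortened $k$ times and lengthened $n-k$ times, so it is divided by $K^{2k-n}$. Hence every entry is at least $K^n$ at the start of each block, and every entry of $\mathbf L^{(N)}$ equals $K^n$. All entries stay in $[K,\lambda^3]$, so Lemma 11 applies at every step.

**The induction.** Write $g_{t,t'}=(g_t)_{t'}$, and similarly for more indices. Define
$$\mathcal N_i(g)=\int_{[1,2]^{N-i}}\|Q(g_{t_{i+1},\dots,t_N})\|_r^r\,dt_{i+1}\cdots dt_N .$$
Then $\mathcal N_{i-1}(g)=\int_1^2\mathcal N_i(g_t)\,dt$. Also $\mathcal N_i^{1/(2r)}$ obeys the triangle inequality, because $Q=|V\cdot|^2$.

We claim that, for all $g$ and all $0\le i\le N$,
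$$\mathcal N_i(g)\lessapprox\lambda^{4/b}\,\mathcal E_{\mathbf L^{(i)}}(g), \tag{5.2}$$
with constants depending on $b$.

For $i=N$, (4.4) gives
$$\mathcal N_N(g)\le\|Qg\|_\infty^{r-1}\|g\|_2^2\lesssim K^{2nd(r-1)}\mathcal E_{\mathbf L^{(N)}}(g),$$
and $K^{2nd(r-1)}=\lambda^{2/(\alpha b)}\le\lambda^{4/b}$.

Suppose (5.2) holds for $i$. Apply it to the pieces of $g_t$ given by Lemma 11. The triangle inequality yields $\mathcal N_i(g_t)\lessapprox\lambda^{4/b}\Psi(t)$. Integrating in $t$ proves (5.2) for $i-1$. The number of steps does not depend on $\lambda$, so the claim follows.

**Conclusion.** Since $U(t)\mathrm{Dil}_K=\mathrm{Dil}_KU(t/K^2)$, we have
$$f_{t_1,\dots,t_N}=\mathrm{Dil}_\lambda U(t_1+\tau)f,\qquad\tau=\sum_{i=2}^NK^{-2(i-1)}t_i\in[0,\tfrac12].$$
For fixed $t_2,\dots,t_N$, the time $t_1+\tau$ covers $[\frac32,2]$. By (4.2), the integral in the proposition is therefore at most $\mathcal N_0(f)$.

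By the monotonicity of $A_L$, we have $\mathcal E_{\mathbf L^{(0)}}(f)\le A_{\lambda^{2\alpha-1}}(f)^{r-1}\|f\|_2^2$. Since $b$ is arbitrary, (5.2) completes the proof. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* For bounded $R$ the theorem is trivial, so let $R$ be large. Put $\lambda=R^{1/2}$ and $L=\lambda^{2\alpha-1}$.

After a linear change of variables, and using the characters $e^{i(x\cdot\xi+t\tau)}$, the function $F_\gamma$ has Fourier support in
$$\{\xi\in B_\gamma,\ |\tau+|\xi|^2/2|\le1\}.$$
The boxes $B_\gamma\subset[-2\lambda,2\lambda]^d$ are disjoint and have sides in $[1/L,1]$. Each $\theta$ is now a unit cube, with centre $\eta_\theta$. Let $\Pi_\theta=\chi((D-\eta_\theta)/\sqrt d)$. Its symbol equals $1$ on $B_\gamma$ whenever $\gamma\prec\theta$.

**Step 1: free solutions.** Consider families $h=(h_\theta)$ indexed by the $O(\lambda^d)$ cubes $\theta$ that occur. Let $\|h\|_{X_p}$ be the $\ell^p$ norm of the numbers $L^{-d/2}\|h_\theta\|_{L^2(J)}$, taken over all $\theta$ and all lattice cubes $J$ of side $L$. With $f=\sum_\theta\Pi_\theta h_\theta$, we claim that
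$$\|U(t)f\|_{L^p(\mathbb R^d\times[3/2,2])}\lessapprox\lambda^{d(\frac12-\frac1p)}L^{d/p}\|h\|_{X_p}. \tag{6.1}$$

We apply Lemma 3 to $\mathcal Th=\lambda^{-d/2}U(t)f$, with the measure $(\lambda/L)^d\,dx\,dt$ on $\mathbb R^d\times[\frac32,2]$. Plancherel's theorem gives $\|f\|_2^2\lesssim L^d\|h\|_{X_2}^2$, which is the required $L^2$ bound. Also $\|\mathcal Th\|_\infty\lesssim(\lambda L)^{d/2}\|h\|_{X_\infty}$.

For the remaining hypothesis, suppose $\|h\|_{X_\infty}=1$. The kernel of $\phi(D-\eta)\Pi_\theta$ is $O(\langle\eta-\eta_\theta\rangle^{-d-1}\langle x\rangle^{-d-1})$. By (4.1) and Cauchy–Schwarz,
$$Qf(x,\eta)\lesssim\sum_\theta\langle\eta-\eta_\theta\rangle^{-d-1}\big(|h_\theta|^2*\langle\cdot\rangle^{-d-1}\big)(x).$$
Averaging in $x$ at scale $L$, that is, taking $v=(L,0)$, shows that $A_L(f)\lesssim1$.

Let $\alpha'\in[\alpha,1]$ be rational, and let $r=1+\frac1{d\alpha'}$. By monotonicity, $A_{\lambda^{2\alpha'-1}}(f)\lesssim1$.

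The function $g=U(t)f$ has frequencies $O(\lambda)$. So $\|g\|_{2r}\lesssim\|\phi(\frac{D-\eta}\lambda)g\|_{2r}$ whenever $|\eta|\le\lambda$. Integrating over these $\eta$ and using (4.1), we get
$$\lambda^{d-dr}\|g\|_{2r}^{2r}\lesssim\|\rho_{[1/\lambda,\lambda]}g\|_r^r .$$
Proposition 10 now gives
$$\|\mathcal Th\|_{2r}^{2r}\lessapprox L^{-d}\|f\|_2^2\lesssim\|h\|_{X_2}^2 .$$
The exponents $2r$ have supremum $2+\frac2{d\alpha}$, so Lemma 3 proves (6.1).

**Step 2: functions near the paraboloid.** Let $F_\theta=\sum_{\gamma\prec\theta}F_\gamma$, $F=\sum_\theta F_\theta$ and $\mathbf F(s)=(F_\theta(\cdot,s))_\theta$. Choose a Schwartz function $\varphi$ with $\int\varphi(s)e^{-is\tau}ds=1$ for $|\tau|\le1$. Then
$$F(t)=\int\varphi(t-s)\,U(t-s)F(s)\,ds .$$

Fix $j\in\frac12\mathbb Z$, and put $h_\theta=U(j-s)F_\theta(s)$. Then
$$U(t-s)F(s)=U(t-j)\sum_\theta\Pi_\theta h_\theta .$$
By Galilean invariance, the kernel of $U(j-s)\Pi_\theta$ has $L^1$ norm $O(\langle j-s\rangle^d)$, uniformly in $\theta$. Translating each component of a family changes its $X_p$ norm by at most a constant factor. Hence $\|h\|_{X_p}\lesssim\langle j-s\rangle^d\|\mathbf F(s)\|_{X_p}$.

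By (6.1) and the decay of $\varphi$,
$$\|F\|_{L^p(\mathbb R^d\times(j+[3/2,2]))}\lessapprox\lambda^{d(\frac12-\frac1p)}L^{d/p}\int\langle j-s\rangle^{-2}\|\mathbf F(s)\|_{X_p}\,ds .$$
Taking $p$-th powers, applying Hölder's inequality and summing in $j$, we obtain
$$\|F\|_p^p\lessapprox\lambda^{d(\frac p2-1)}\int L^d\|\mathbf F(s)\|_{X_p}^p\,ds. \tag{6.2}$$

**Step 3: local orthogonality.** Let $\omega_J$ be a Schwartz cutoff adapted to $J$, with $|\omega_J|\ge1$ on $J$ and Fourier support in $B(0,1/L)$. The boxes $B_\gamma$ are disjoint and have sides at least $1/L$, so their $1/L$-neighbourhoods have bounded overlap. By Plancherel's theorem,
$$\|F_\theta(s)\|_{L^2(J)}^2\lesssim\int\sum_{\gamma\prec\theta}|F_\gamma(s)|^2\,|\omega_J|^2 .$$
Since $\int|\omega_J|^2\lesssim L^d$ and $\sum_J|\omega_J|^2\lesssim1$, Hölder's inequality gives
$$L^d\|\mathbf F(s)\|_{X_p}^p\lesssim\sum_\theta\Big\|\Big(\sum_{\gamma\prec\theta}|F_\gamma(s)|^2\Big)^{1/2}\Big\|_p^p .$$
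Inserting this into (6.2) proves the theorem. ∎

*Proof of Corollary 2.* (a) Apply Theorem 1 with $\alpha=\max_i\alpha_i$. For each $\theta$ there are $O(R^{|\vec\alpha|-d/2})$ caps $\gamma\prec\theta$. Hölder's inequality in $\gamma$ then gives (1.1).

(b) Put $R=N^{2-\sigma}$ and $\alpha=1/(2-\sigma)$, so that $N=R^\alpha$. Use the cubes of side $1/N$ centred at the points $k/N$.

Let $F_\gamma$ be $a_ke(x\cdot k/N+t|k|^2/N^2)$ multiplied by a cutoff. The cutoff is adapted to $[0,R]^d\times N^2I$ and has Fourier support in $B(0,c/R)$, with $c$ small. By (a) and periodicity in $x$, the integral in (b) is $\lessapprox N^{dp/2-\sigma}$ for $p\le p_\alpha:=2+\frac2{d\alpha}$.

For $p>p_\alpha$, bound the remaining $p-p_\alpha$ powers of the sum by $N^{d(p-p_\alpha)}$. This gives $N^{dp_\alpha/2-\sigma+d(p-p_\alpha)}=N^{dp-d-2}$. ∎
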